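\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\begin{document}
\title{Holomorphic discs and rational curves in Calabi-Yau hypersurfaces near the large complex limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Calabi-Yau hypersurfaces $X=\{z_1\cdots z_{n+2}=tF\}$ in $\C P^{n+1}$, for $n\geq 3$ and a fixed small $t$. In the first part of this paper we construct holomorphic discs in $X$ along arbitrarily long tropical paths. We deduce that the fibers of Goldstein's Special Lagrangian fibration which bound a holomorphic disc are dense in the base.

In the second part we prove that Runge's theorem holds for $X$: every holomorphic map from a neighbourhood of a compact set $K\subset\C$ to $X$ is a uniform limit on $K$ of rational curves. So rational curves are dense in the Euclidean topology, and a single rational curve passes arbitrarily close to any finite set of points. This applies to an open set of quintic threefolds, where the curves can be taken to be infinitesimally rigid.
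\end{abstract}

\section{Introduction}
In \cite{Gold} Goldstein perturbed the torus orbits on the singular hypersurface $z_1\cdots z_{n+2}=0$ to Special Lagrangian (SLag) fibrations on large parts of the nearby Calabi-Yau hypersurfaces. Such fibrations are one half of the picture of mirror symmetry proposed in \cite{SYZ}. They are now known to exist, on regions of almost full volume, for the Ricci-flat metrics of every polarized maximal degeneration \cite{Li,BL}. The other half of the picture consists of the instantons: holomorphic discs with boundary on the fibers, and rational curves. This paper is about where the instantons lie.

Throughout, $n\geq3$ and $N=n+2$. A form $F$ of degree $N$ on $\C^N$ is {\em nondegenerate} if the polynomials $z_l\,\partial F/\partial z_l$ have no common zero except $0$. The general form and the Fermat form $\sum z_l^N$ are nondegenerate. We put
\[X=X_{t,F}=\{z_1\cdots z_N=tF(z)\}\subset \C P^{n+1}.\]

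In the first part of the paper we study discs. The SLag fibers which bound a holomorphic disc make up the walls along which the mirror must be corrected (see \cite{Aur}). We will show (Theorem 1) that for each small $t$ the walls of Goldstein's fibration are dense.

The second part contains the main result (Theorem 2):
\begin{quote}
{\em For each small $t\neq0$, every holomorphic map from a neighbourhood of a compact set $K\subsetneq\C P^1$ to $X$ is a uniform limit on $K$ of unobstructed rational curves $\C P^1\to X$.}
\end{quote}
No rational curve passes through a very general point of $X$, since $X$ is not uniruled. The theorem says that up to an arbitrarily small error $X$ nevertheless behaves like a rationally connected variety. In particular its rational curves are dense (Corollary 1).

Euclidean density of rational curves was proved for very general projective K3 surfaces by Chen and Lewis \cite{CL}. On a general quintic Clemens \cite{Cl} and Katz \cite{Ka} found rigid rational curves of unbounded degree, without control of their position. We know of no earlier proof of Euclidean density for a smooth Calabi-Yau hypersurface of dimension at least 3 in projective space. The Runge theorems of \cite{Gou} and \cite{DGX} need rational curves that move freely. The Oka property of certain Calabi-Yau manifolds \cite{XZ} gives approximation by entire maps, which need not be algebraic. Tropical curves have been lifted to degenerating hypersurfaces by Nishinou \cite{Ni}, but such a lift is controlled only when $t$ is small in terms of the curve. To prove density one has to control curves of unbounded degree for one value of $t$.

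We do this with finitely many families of holomorphic annuli, which can be attached to each other in any order. Their transition maps form a blender, a device from dynamics due to Bonatti and D\'{\i}az \cite{BD}. An infinite chain of annuli is a limit of finite chains that end in a disc, and by the blender property the infinite chains fill open sets. Spheres completed by infinite chains thus replace the missing free rational curves. We graft many of them onto the given map, following the idea of Donaldson \cite{Don} and Gournay \cite{Gou}. Finally we remove the obstructions and cut the chains.

The proofs need $t$ to be small. For hypersurfaces far from the limit we obtain only a statement in the Zariski topology (Corollary 2).

\section{Holomorphic discs near the large complex limit}
We work along a {\em degenerating sequence}: $t\to0$, $t\neq0$, and $F$ tends to a nondegenerate form. The symbols $o(1)$, $O(1)$ and the word ``eventually'' refer to this sequence, and $L=-\log|t|$. Nondegeneracy implies that $F(e_a)\neq0$ and that $F(e_a+se_b)$ has $N$ simple nonzero roots $s$. Here $e_1,\ldots,e_N$ is the standard basis.

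A map on a compact domain is called holomorphic if it is continuous, and holomorphic in the interior. We use sup norms, and the max norm on products. By the Cauchy estimates, a holomorphic map of Banach spaces which is $o(1)$ on a ball has Lipschitz constant $o(1)$ on a smaller ball. We use this whenever we apply the contraction principle or the implicit function theorem.

\subsection{Collars and links}
Put $E=\C^N/\C(1,\ldots,1)$, $E_q=E/\C e_q$ and
\[H_a=\Big\{x\in E: Nx_a=\sum x_l\Big\},\]
\[B_a=\Big\{u\in \re E: Nu_a-\sum u_l=1,\ u_a>u_l \mbox{ for } l\neq a\Big\}.\]
The $B_a$ are the open facets of the tropical sphere of $X$.

Fix $\theta>0$. Suppose that $\max_{l\neq q}|z_l|=1$ and $|\prod_{l\neq q}z_l|\geq|t|^{1-\theta}$. By Rouch\'e's theorem the equation of $X$ has exactly one root with $|z_q|\leq1$, and this root is $O(|t|^\theta)$. So $x=\log z\in E_q$ gives local coordinates on a region of $X$, the {\em $q$-chart}. There the holomorphic volume form is a constant times $(1+o(1))dx$. For $a\neq q$ we identify both $H_a$ and the complex affine span of $B_a$ with $E_q$, by projection.

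Let $\mathbb{A}=\{1/2\leq|w|\leq2\}$ and let $v\in H_a$ be integral. A {\em collar} of slope $v$ is a map $\mathbb{A}\to X$ given in a $q$-chart by
\[x(w)=v\log w+L\xi+\varphi_-(w)+\varphi_+(w),\qquad \re\xi\in B_a,\]
where $\varphi_-$ and $\varphi_+$ contain only negative and only positive powers of $w$. We call $(\xi,\varphi_-,\varphi_+)$ its {\em data}. Bounded data with $\re\xi$ in a compact subset of $B_a$ eventually define a collar. Adding $2\pi i/L$ times an integral vector to $\xi$ does not change the collar.

Let $U\subset B_a$ be open and let $g:U\to B_b$ be real affine. A {\em link} over $g$, from slope $v$ to slope $v'$, is a holomorphic family of annuli $\{|w|\geq1/2,\ |w'|\leq2\}\to X$, where $w'/w$ is constant on each annulus. Its parameters are $(\xi,\varphi,\psi)$, and the two ends must be collars of slopes $v,v'$ with data
\[(\xi,\varphi,0)+o(1),\qquad (g\xi,0,\psi)+o(1).\]
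The family must be eventually defined, with uniform errors, on every bounded set of parameters with $\re\xi$ in a compact subset of $U$. We also ask that $\varphi_+$ of the first collar be $o(1)$ on all of $|w|\leq4$.

Links can be composed. Indeed the collars in the middle coincide exactly when $(\xi_2-g_1\xi_1,\varphi_2,\psi_1)$ equals a certain $o(1)$ holomorphic function of the parameters, and this equation is solved by contraction.

\begin{lem}
Let $v\in H_a$ be integral with $d=v_b-v_a>0$. Let $v'=v+\sum_{l\neq a,b}n_le_l$ with integers $n_l\geq0$, $\sum n_l=Nd$. For $\xi\in U\subset B_a$ put $s=(\xi_a-\xi_b)/d$ and $u=\xi+sv$. Suppose that $u_l<u_a$ for $l\neq a,b$, and that $g\xi=u+s'v'\in B_b$, where $s'$ is a positive affine function on $U$. Then there is a link over $g$ from $v$ to $v'$.
\end{lem}
{\bf Proof:} Normalize the $a$-th component of all vectors to be $0$. Then $u_b=0$, $\sum u_l=-1$, $\sum v_l=0$, $\sum\varphi_l=0$ and $\sum\psi_l=N\psi_b$. Put $\tau=e^{-sL}w=e^{s'L}w'$. Divide the $Nd$ simple roots $\tau_k^0$ of $F(e_a+\tau^de_b)$ into sets $I_l$ of size $n_l$, with $I_a=I_b=\emptyset$. Put
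\[z_l=e^{Lu_l+\varphi_l(w)+\psi_l(w')}\,\tau^{v_l}\prod_{k\in I_l}(1-\tau/\tau_k),\]
and multiply one coordinate $z_j$, $j\neq a,b$, by $e^{\gamma(\tau)}$. The unknowns are points $\tau_k$ near $\tau_k^0$ and a bounded holomorphic function $\gamma$.

On the whole annulus $z_l=o(1)\max(|z_a|,|z_b|)$ for $l\neq a,b$. Also $\varphi$ and $\psi$ are $o(1)$ where $\log|\tau|$ is bounded. So $F(z(\tau))$ has exactly $Nd$ zeros $\tilde\tau_k=\tau_k^0+o(1)$, and
\[F(z(\tau))=F(e_a)\,e^{N\psi_b+R}\prod_k(1-\tau/\tilde\tau_k),\qquad R=o(1).\]
Here $e^R=1+o(1)$ is clear on the two boundary circles, and follows inside by the maximum principle. Hence the annulus lies in $X$ if
\[\tau_k=\tilde\tau_k,\qquad\gamma=\log(e^LtF(e_a))+R.\]
The right sides are holomorphic in the unknowns and within $o(1)$ of bounded constants, so we can solve by contraction. The data of the ends are read off from the formula for $z_l$; bounded constants change $\xi$ by $O(1/L)$. Q.E.D.

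\begin{lem}
Let $p,q,a,b$ be distinct and $v=-e_q-(N-1)e_p$. Consider those $\xi$ with $\re\xi\in B_q$, $\xi_a=\xi_b$, and $\re\xi_l<\re\xi_a$ for $l\neq p,q,a,b$. There is a holomorphic family of discs $\{|w|\geq1/2\}\cup\{\infty\}\to X$ bounded by collars of slope $v$ with data $(\xi,\varphi,0)+o(1)$.
\end{lem}
{\bf Proof:} Normalize as before. Put $s=\xi_q$, $u=\xi+sv$ and $y=e^{sL}/w$. Take
\[z_b=\beta e^{\varphi_b},\qquad z_q=ye^{\varphi_q},\qquad z_p=e^{Lu_p+\varphi_p+\gamma}Q(y),\]
and $z_l=e^{Lu_l+\varphi_l}$ for the other $l$. The unknowns are a number $\beta$ near a root of $F(e_a+\beta e_b)$, a monic polynomial $Q$ of degree $N-1$, and a bounded function $\gamma$. As in Lemma 1, $F(z)=F(e_q)e^{N\varphi_q+R}\tilde Q(y)$, where $R=o(1)$ and
\[\tilde Q(y)=F(e_a+\beta e_b+ye_q)/F(e_q)+o(1)\]
is monic of degree $N$. The disc lies in $X$ if
\[\tilde Q(0)=0,\qquad Q=(\tilde Q-\tilde Q(0))/y,\qquad \gamma=\log(e^LtF(e_q)/\beta)+R.\]
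The root is simple, so the implicit function theorem applies. Q.E.D.

\subsection{Tropical paths}
Fix $p\neq q$ and let $J$ be the set of the other $n$ indices. Put
\[V=\Big\{c\in\R^J:\sum c_l=0\Big\},\qquad \Delta=\Big\{Y\in\R^J_{>0}:\sum Y_l=1\Big\}.\]
Normalize $\sum_Ju_l=0$, and put $Y_l=1/n-u_l$ and $\sigma=u_p-u_q$. In these coordinates $B_p=\{Y\in\Delta,\ 0<\sigma<n\min Y_l\}$. The slope $v_0=e_p+(N-1)e_q$ keeps $Y$ fixed and decreases $\sigma$.

A {\em move} of type $b\in J$ consists of speeds $\alpha,\alpha'>0$ and a vector $c\in V$ with
\[\alpha'=\alpha+Nc_b,\qquad |c_l|<2\min(\alpha,\alpha').\]
It acts by $gY=Y-NY_b\,c/\alpha'$. The determinant of $g$ on $V$ is $\alpha/\alpha'$. Put
\[S=\frac{NY_b}{\alpha'},\qquad s_1=\frac{\alpha'S}{(N-1)\alpha+\alpha'},\qquad s_2=\frac{(N-1)\alpha'S}{\alpha+(N-1)\alpha'}.\]
The move is {\em valid} at $Y$ if $Y,gY\in\Delta$ and the $b$-th coordinate of $Y-sc$ is strictly the smallest at $s=s_1$ and at $s=s_2$. This is an open condition. The reverse move $(\alpha',\alpha,-c)$ is then valid at $gY$ and acts by $g^{-1}$.

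To a valid move we attach the following path, for $0\leq s\leq S$:
\begin{align*}
u_l&=1/n-Y_l+sc_l\qquad(l\in J),\\
u_p&=1/n+\max\big(-(N-1)\alpha s,\ \alpha'(s-S)\big),\\
u_q&=1/n+\max\big(-\alpha s,\ (N-1)\alpha'(s-S)\big).
\end{align*}
Substitution shows that it lies in $B_q$ on $(0,s_1)$, in $B_b$ on $(s_1,s_2)$ and in $B_p$ on $(s_2,S)$. It joins the points $Y$ and $gY$ of the face $\sigma=0$. At $s_1$ the slope of $u_p$ jumps by $N(\alpha+c_b)$, and at $s_2$ the slope of $u_q$ jumps by $N(\alpha'-c_b)$. If the next move has initial speed $\alpha'$ and vector $c'$, then the jump at the junction is $\sum_J(N\alpha'+c'_l-c_l)e_l$. Its coefficients are positive, and their sum is $Nd$ with $d=n\alpha'$. So all three jumps have the form required in Lemma 1.

A {\em route} is a finite sequence of moves with matching speeds. It is {\em integral} if all its speeds and vectors are integral. Suppose that an integral route acts by $g$ and that its last move has $c=0$. Where it is valid, Lemma 1 gives a link over $(Y,\sigma)\mapsto(gY,\sigma^*)$, for any constant $\sigma^*$ with $(gY,\sigma^*)\in B_p$. The two slopes are $v_0$ times the initial and the final speed. From now on $m$ ranges over the even powers of $N+1$.

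\begin{lem}
(a) Let $Y,Y'\in\Delta$ and $A\in SL(V)$. There is a route from speed $1$ to speed $1$, valid at $Y$, which acts by the affine map $g$ with $gY=Y'$ and linear part $A$. The small translates of $g$ are given by such routes too, all valid on one neighbourhood of $Y$.

(b) Any route from speed $1$ to speed $1$ is the limit, after division by $m$, of integral routes from speed $m$ to speed $m$. A last move with $c=0$ can be kept.

(c) There are hyperplanes $\Pi_m\to\Pi$, an open set $\Omega\subset\Delta$ meeting $\Pi$, and integral routes from speed $m$ to speed $1$ which are valid on $\Pi_m\cap\Omega$ and map it into $\{Y_a=Y_b<Y_l \mbox{ for } l\neq a,b\}$.
\end{lem}
{\bf Proof:} (a) Two nearby points $Z,Z'$ and a type $b$ determine a move up to scale, by $\alpha'=\alpha Z_b/Z'_b$ and $c=\alpha'(Z-Z')/(NZ_b)$. For it $s_1/S$ and $1-s_2/S$ are close to $1/N$.

Let $Z^0\in\Delta$, and let $b$ be any index at which $Z^0_b$ is minimal. Choose a nearby point $Z^b$ whose $b$-th coordinate is strictly the smallest. If $Z,Z'$ are close enough to $Z^0$, the moves of type $b$ from $Z$ to $Z^b$ and from $Z^b$ to $Z'$ are valid. Since $\Delta$ is connected, any two points are joined by a route.

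The two moves together act by $Y\mapsto Y+Y_b\kappa_b$, where $\kappa_b=(Z'-Z)/Z_b$ is an arbitrary small element of $V$. At the barycenter every $b$ is allowed. The product of these $n$ maps defines a local diffeomorphism from $V^n$ to the affine group. So we get every affine map near the identity, by routes depending continuously on it. Hence the linear parts of loops at the barycenter exhaust $GL^+(V)$. Now go from $Y$ to the barycenter, insert a suitable loop and a small translation, and go on to $Y'$. The speed returns to $1$ because the determinant is $1$.

(b) Multiply by $m$ and round the speeds to integers congruent to $1$ modulo $N$. Then $c_b=(\alpha'-\alpha)/N$ is an integer. Round the other $c_l$ so that the sum is $0$.

(c) Fix $a\neq b$ in $J$ and let $\Omega=\{Y_a+Y_b<Y_l \mbox{ for } l\neq a,b\}$. The move of type $b$ with $c=\alpha(e_b-e_a)$ has $\alpha'=(N+1)\alpha$. It divides $Y_b$ by $N+1$, and fixes $Y_a+Y_b$ and the other coordinates. At $s_1$ the $b$-th and $a$-th coordinates are $Y_b/2$ and $Y_a+Y_b/2$, so the move is valid on $\Omega$. Start with speed $1$ on $\{Y_a=Y_b\}$, and alternate this move with the one in which $a$ and $b$ are exchanged. At speed $m$ we reach a hyperplane $\Pi_m=\{Y_a=\mu_m(Y_a+Y_b)\}$, where $\mu_m\to1/(N+2)$. Reverse these routes. Q.E.D.

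\subsection{Capping systems}
Put $\Lambda=4^{n-2}\geq4$ and $\epsilon=1/(100\Lambda)$. A {\em window} is a system of affine coordinates $(\zeta,\eta,P)$ on the data of collars of a given slope. Here $P=\varphi_+$, $\zeta$ is one coordinate of $\xi$, and $\eta$ consists of $\varphi_-$ and the other coordinates of $\xi$.

A {\em cap} is a holomorphic, $1/3$-Lipschitz map $\kappa:\eta\mapsto(\zeta,P)$ between unit balls. It is {\em genuine} if the collars on its graph extend to a holomorphic family of discs $\{|w|\geq1/2\}\cup\{\infty\}\to X$.

A {\em letter} $k$ with center $\zeta^k$, $|\zeta^k|\leq1/2$, is a holomorphic family of annuli in $X$ parametrized by $(\zeta',P',\eta)$ in the unit ball. In two given windows its ends $(\zeta,\eta,P)$ and $(\zeta',\eta',P')$ must satisfy
\begin{equation}\label{letter}
\zeta=\zeta^k+\zeta'/\Lambda+R_1,\qquad P=R_2,\qquad \eta'=D\eta+R_3.
\end{equation}
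Here $D$ is linear with $\|D\|\leq1/4$, and the $R_j(\zeta',P',\eta)$ have norm and Lipschitz constant at most $\epsilon$.

A word $k_1k_2\ldots$ gives a chain of equations (\ref{letter}) for collars $(\zeta_s,\eta_s,P_s)$, $s\geq0$. If the word is finite we require the last collar to lie on a given cap. For given $\eta_0$ the system is a $1/3$-contraction. So it defines a cap $\eta_0\mapsto(\zeta_0,P_0)$, which is genuine if the word is finite and the last cap is genuine.

Suppose that two words share $r$ letters, and let $d_s$ be the distance between their $s$-th collars for the same $\eta_0$. Then $d_0\leq d_1/3$, and $d_s\leq\max(d_{s-1},d_{s+1})/3$ for $0<s<r$. Hence
\begin{equation}\label{close}
\|\kappa-\tilde\kappa\|\leq2\cdot3^{-r}.
\end{equation}

A {\em capping system} on $X$ consists of the following.
\begin{itemize}
\item Two windows, an entry letter with center $0$ from the first to the second, and a genuine cap in the second.
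\item Finitely many letters from the second window to itself, whose centers are $1/(8\Lambda)$-dense in $|\zeta|\leq1/2$.
\item A {\em prefix} $k_1\ldots k_r$ beginning with the entry letter, and a {\em tolerance} in $(0,1/4]$. For $0\le s<r$, every solution of the first $s$ equations with $\|(\zeta_0,\eta_0)\|$ within the tolerance must satisfy $|\zeta_s-\zeta^{k_{s+1}}|\leq1/(6\Lambda)$.
\end{itemize}
Its {\em virtual caps} are the caps of the infinite words beginning with the prefix. By (\ref{close}) they form a compact set, and each of them is a uniform limit of genuine caps.

\begin{lem}
Let $\xi^0\in B_p$ and $q\neq p$. For every large $m$ there is a basis of $(E_q/\C v_0)^*$ with the following property. Let $\ell$ belong to this basis and let $\theta>0$. Then eventually $X$ has a capping system for the slope $mv_0$, with first window centered at $\xi^0$. This window and the tolerance are fixed along the sequence. On the caps $P=o(1)$ for $|w|\leq4$, and the tangent vectors to virtual caps over $\|\eta\|\leq1/2$ satisfy
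\begin{equation}\label{conormal}
|\ell(\dot\xi)|\leq\theta\,(|\dot\xi|+\|\dot\varphi_-\|).
\end{equation}
\end{lem}
{\bf Proof:} Write $V=\R\times\R^{n-2}$ and $A(\zeta,y)=(\Lambda\zeta,y/4)$, so $A\in SL(V)$. Let $M\in SL(V)$ be a signed permutation matrix. Write $\xi^0=(Y^0,\sigma^0)$, and choose $(Y^*,\sigma^*)\in B_p$ such that $Y^*$ has a unique smallest coordinate. For a small $r_0>0$ define the two windows by
\[(Y,\sigma)=(Y^0,\sigma^0)+r_0(M(\zeta,y),\sigma_1),\qquad (Y,\sigma)=(Y^*,\sigma^*)+r_0((\zeta,y),\sigma_1),\]
with $\eta=(y,\sigma_1,\varphi_-)$. Put $D\eta=(y/4,0,0)$, and fix the centers $\zeta^k$.

If $r_0$ is small, Lemma 3(a) gives routes valid on the boxes of radius $2$ which act as follows:
\begin{itemize}
\item by $A$, from the first window to the second;
\item by $(\zeta,y)\mapsto A(\zeta-\re\zeta^k,y)$ in the second window;
\item by a map sending the second box into $\Omega$ and $\{\zeta=0\}$ to $\Pi$.
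\end{itemize}
Append a move with $c=0$ to the routes of the first two kinds. Then make all routes integral by Lemma 3(b), taking $m$ so large that the maps change by much less than $\epsilon$.

The first two kinds give links. The lattice $(2\pi i/L)\mathbb{Z}^N$ becomes dense in $i\R^N$, so we may subtract $i\Lambda\im\zeta^k+o(1)$ from $\zeta'$. By the inverse function theorem we can use $(\zeta',P',\eta)$ as parameters. This gives the letters.

Continue the third route by the route of Lemma 3(c). Cross once more from $B_p$ to $B_q$, with $c'=0$. The slope becomes $-e_q-(N-1)e_p$, and we attach the discs of Lemma 2. The matching condition is an $o(1)$ perturbation of $P=0$ together with one affine equation close to $\zeta=0$. This gives the genuine cap.

Along the sequence the letters converge to affine ones, in which $P=0$ and only $\zeta,y$ are transmitted. Run the limit system from $(\zeta_0,\eta_0)=0$, always choosing a letter with $|\zeta_s-\zeta^k|\leq1/(8\Lambda)$. The orbit stays in the ball of radius $1/2$. We get an infinite word, whose limit cap is an affine graph $\zeta=\ell'(y)$, $P=0$. Put $\ell=d\zeta-d\ell'$, and take the first $r$ letters as the prefix. By continuity a small fixed tolerance eventually works. By (\ref{close}) all virtual caps are within $2\cdot3^{-r}+o(1)$ of the limit cap, which gives (\ref{conormal}) for large $r$.

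Finally choose $n-1$ matrices $M$ so that $\pm\zeta$ runs through the coordinates of $V$. Since $\|d\ell'\|\leq1/3$, the resulting covectors are independent by diagonal dominance. Q.E.D.

A single cap imposes one complex condition too many. The next lemma says that the choice of the cap makes up for it, simultaneously at any number of collars.

\begin{lem}
Take finitely many capping systems on $X$, indexed by $h$. Let $\Psi:(P_h)_h\mapsto(\zeta_h,\eta_h)_h$ be $1$-Lipschitz on the unit ball, with each $\|(\zeta_h,\eta_h)\|$ within the tolerance of the $h$-th system. Then there are $P$ and virtual caps $\kappa_h$ with $(\zeta_h,P_h)=\kappa_h(\eta_h)$ for all $h$.

The solution can be chosen stable, in the following sense. Let $\tilde\Psi$ be another such map, possibly with more indices, whose old components are everywhere within $\delta$ of those of $\Psi$. As $\delta\to0$ it has a solution, again stable, with $\tilde P_h-P_h=O(\delta)$ and $\tilde\kappa_h\to\kappa_h$ for the old $h$.
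\end{lem}
{\bf Proof:} We construct $1$-Lipschitz maps $\Psi_s$ of norm at most $1/2$, starting with $\Psi_0=\Psi$. Call a choice of letters admissible at step $s$ if for each $h$ the $\zeta_h$-component of $\Psi_s(0)$ is within $1/(4\Lambda)$ of the center. Given such letters and $P'$, substitute
\[(\zeta,\eta)=\Psi_s(R_2),\qquad\zeta'=\Lambda(\zeta-\zeta^k-R_1)\]
into the functions $R_1,R_2$. This is a fixed point problem for $(R_1,R_2)$ in the $\epsilon$-ball, with contraction constant $2\Lambda\epsilon$. Its solution is $\epsilon$-Lipschitz in $P'$. Put $G_s(P')=R_2$ and $\Psi_{s+1}(P')=(\zeta',\eta')$. We have $|\zeta'|\leq1/4+2\Lambda\epsilon$ and $\|\eta'\|\leq1/8+\epsilon$, and the Lipschitz constant of $\Psi_{s+1}$ is at most $2\Lambda\epsilon$. So the construction continues.

For each $h$ we first follow the prefix, and then take the nearest center. All distances to the centers are then at most $1/(6\Lambda)$. The points $P_s=\lim_rG_s\circ\cdots\circ G_r(0)$ and $(\zeta_s,\eta_s)=\Psi_s(P_s)$ solve the infinite chain of equations. This proves the first claim.

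For stability we use only that the supremum of the distances to the centers is less than $1/(4\Lambda)$. While the letters agree, the old components of $\tilde\Psi_s$ and $\tilde G_s$ are within $(2\Lambda)^s\delta$ of $\Psi_s$ and $G_s$. So we can keep the old letters, with half the old margin, for $r$ steps, where $(2\Lambda)^{-r}=O(\delta)$. After that we take nearest centers. The caps converge by (\ref{close}), and at the old indices
\[\|\tilde P_0-P_0\|\leq\sum_{s<r}(2\Lambda\epsilon)^s\delta+2\epsilon^r=O(\delta).\qquad\mbox{Q.E.D.}\]

\subsection{Discs with boundary on the SLag tori}
Fix a nondegenerate $F$, an index $q$ and a bounded open set $U\subset\re E_q$. Consider a family of tori in the $q$-chart of the form
\[T_{t,u}=\{\re x=u+\chi_t(u,\im x)\},\]
defined for $u$ near $\overline U$, with $\chi_t\to0$ in $C^\infty$ as $t\to0$. The SLag fibers of \cite[Theorem 3]{Gold} have this form. Indeed they depend smoothly on the equation of the hypersurface, and for $t=0$ they are the torus orbits in $\{z_q=0\}$.

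\begin{thm}
For each small $t\neq0$, the set of $u$ for which $T_{t,u}$ bounds a nonconstant holomorphic disc in $X$ is dense in $U$.
\end{thm}
{\bf Proof:} Otherwise there is a degenerating sequence with points $u_t\in U$ outside the closure of this set. Choose $p\neq q$ and $0<s<1/n$, so that $\xi^0=se_p\in E_q$ lies in $B_p$. Take a capping system at $\xi^0$ from Lemma 4; its slope in $E_q$ is $v=me_p$. Put $r=e^{sL/m}$, and on $1\leq|w|\leq2r$ consider
\[x=v\log w+u+i\vartheta+\varphi(w)+P(w/r).\]
Here $\vartheta$ is real, and $\varphi$ is holomorphic and $C^{1/2}$ on $|w|\geq1$ with $\varphi(\infty)$ real. The circle $|w|=1$ maps to $T_{t,u}$ if $\re(\varphi+P(w/r))=\chi_t(u,\im x)$ on it. Taking the real part of the boundary values of $\varphi$ is an isomorphism. So this equation has a solution $\varphi(u,\vartheta,P)$, which is $o(1)$ in $C^1$.

The collar at $|w|=r$ has $\xi=\xi^0+(u+i\vartheta+\varphi(\infty))/L$ and $\varphi_-=O(1/r)$. Lemma 5, applied with $u=u_t$ and $\vartheta=0$, gives $P$ and a virtual cap $\kappa=(\kappa^1,\kappa^2)$ with
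\[L(\zeta-\kappa^1(\eta))=0,\qquad P-\kappa^2(\eta)=0.\]
Up to $o(1)$, the differential of the first equation is a complex linear form in $\dot u+i\dot\vartheta$ with norm bounded below, and that of the second is $\dot P$. So eventually the system is a submersion at this solution. Fix such a $t$, and approximate $\kappa$ by genuine caps. We get discs with boundary on $T_{t,u}$ for $u$ arbitrarily close to $u_t$, a contradiction. Q.E.D.

\section{Rational curves near the large complex limit}
\begin{thm}
Let $n\geq3$ and let ${\cal F}$ be a compact set of nondegenerate forms. There is $t_0>0$ such that for $F\in{\cal F}$ and $0<|t|<t_0$ the hypersurface $X$ is smooth and has the following property. Let $K\subsetneq\C P^1$ be compact and let $f$ be a holomorphic map from a neighbourhood of $K$ to $X$. Then there are nonconstant holomorphic maps $f_j:\C P^1\to X$ with $H^1(\C P^1,f_j^*TX)=0$ which converge to $f$ uniformly on $K$.
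\end{thm}
The proof occupies Sections 3.1--3.4. We use two facts about maps to an arbitrary complex manifold $Z$.
\begin{itemize}
\item The holomorphic maps from a smoothly bounded compact domain in $\C P^1$ with nonempty boundary to $Z$ form a complex Banach manifold. Its tangent space at $f$ is the space of holomorphic sections of $f^*TZ$ \cite[Theorem 1.1]{Fo}.
\item Let $S\subsetneq\C P^1$ be compact with finitely many complementary components. A continuous map $S\to Z$, holomorphic in the interior, is a uniform limit of maps holomorphic near $S$ (Mergelyan's theorem, \cite[Theorem 1.13.1]{AFL}).
\end{itemize}

\subsection{Virtual curves}
All capping systems below come from Lemma 4, far along the sequence. A collar is {\em tame} if $\varphi_\pm$ extend to a neighbourhood of $1/4\leq|w|\leq4$ and are small there, in terms of $n$ only. On a cap this is automatic for $\varphi_+$.

Take finitely many disjoint discs $\{|w_h|\geq1/2\}$ in $\C P^1$, where the $w_h$ are M\"obius coordinates. Let $\Sigma$ be the complement of the {\em holes} $\{|w_h|>2\}$. A {\em virtual curve} is a holomorphic map $f:\Sigma\to X$, with a virtual cap for each hole, such that each annulus $1/2\leq|w_h|\leq2$ is a tame collar on the graph of its cap.

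On a collar we identify the sections of $f^*TX$ with the space $W$ of holomorphic maps $\mathbb{A}\to E_q$. Let $T_h\subset W$ be the tangent space of the graph of the cap, and put
\[\hat T_h=T_h+\C\,w^2x'(w).\]
The extra direction moves the hole. Let $S(f)$ be the space of holomorphic sections of $f^*TX$ on $\Sigma$ which satisfy the boundary conditions $s\in\hat T_h$. Such sections extend with bounds to a neighbourhood of $\Sigma$, because $P$ is bounded on $|w|\leq4$ along each cap. So Montel's theorem applies to them up to the boundary.

\begin{lem}
(a) Let $\vartheta$ be a holomorphic vector field on the $h$-th collar. Then $df(\vartheta)\in\hat T_h$ if and only if $\vartheta$ extends over the hole.

(b) $\dim S(f)\geq n$. If equality holds, then away from the discs $f$ is a locally uniform limit of rational curves $f_j$ with $H^1(f_j^*TX)=0$.

(c) Let $\dim S(f)>n$. For a generic point $w_0$ outside the discs there is a covector $\lambda\neq0$ at $f(w_0)$ with the following property. If a section satisfies the boundary conditions and is holomorphic except for a simple pole at $w_0$, then $\lambda$ annihilates its residue.
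\end{lem}
{\bf Proof:} (a) Suppose first that the cap is genuine, and let $H\subset W$ consist of the sections which extend over its disc. Glue $f^*TX$ on the disc to the trivial bundle on $|w|\leq2$. The holomorphic volume form shows that the result has degree $0$. So the projection of $H$ to the nonpositive powers is Fredholm of index $0$. The subspace $T_h\subset H$ projects isomorphically to a hyperplane, so it has codimension $1$ in $H$.

Now $w^2x'\in H$, and by tameness it is close to $vw$. On $T_h$ the positive part is bounded by the remaining part, so $w^2x'$ is at a definite distance from $T_h$. Hence $\hat T_h=H$. This gives the ``if'' part for genuine caps. It follows for virtual caps by passing to the limit at a fixed $\eta$.

Conversely let $df(\vartheta)\in\hat T_h$. Subtracting a field that extends, we get $\psi\cdot wx'\in T_h$, where $\psi$ has only positive powers. Since $wx'$ is close to $v$, the same bound forces $\psi=0$.

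(b) Extend $f^*TX$ trivially over the holes by the charts. The result has degree $0$. So the map sending a section over $\Sigma$ to its positive parts on the collars is Fredholm of index $n$. The differentials of the caps are compact, and each $\hat T_h$ adds one condition and one parameter. Hence the map
\[{\cal D}:\Gamma(\Sigma,f^*TX)\to\bigoplus_hW/\hat T_h,\]
whose kernel is $S(f)$, has index $n$.

For the nonlinear problem cut $\Sigma$ back to $|w_h|\leq1/3$. The unknowns are a map on this domain, numbers $a_h$ near $0$, and the $P_h$. Put $\tilde w=w/(1-a_hw)$. The first equation says that
\begin{equation}\label{hole}
x-v\log\tilde w-P_h(\tilde w)\quad\mbox{extends holomorphically over the hole,}
\end{equation}
i.e.\ that its positive part vanishes. The nonpositive part of (\ref{hole}) defines $(\zeta_h,\eta_h)$ for a collar in the coordinate $\tilde w$. The second equation is $(\zeta_h,P_h)=\kappa_h(\eta_h)$. This system is holomorphic. Its linearization has kernel $S(f)$, and index $n$ by the same count.

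If $\dim S(f)=n$, the system is a submersion. So it has nearby regular solutions $f_j$ when the caps are replaced by nearby genuine ones. These extend to $\C P^1$. Since $\hat T_h=H$ for them, $h^0(f_j^*TX)=n$, and $h^1=0$ by Riemann-Roch.

(c) Let $\mu\neq0$ be a functional on $\bigoplus W$ which annihilates all $\hat T_h$ and all sections over $\Sigma$. Trivialize $f^*TX$ over $\Sigma$ and put $\lambda_{w_0}(\rho)=\mu(\rho/(w-w_0))$, where $w$ is an affine coordinate. This has the stated property and is holomorphic in $w_0$. It is not identically zero, since by Runge's theorem these fractions and the sections over $\Sigma$ span a dense subspace of $\bigoplus W$. Q.E.D.

\subsection{Bubbles through every point}
Let $y$ be a holomorphic chart from an open subset of $X$ onto the unit ball of $\C^n$, and let $0<\delta<1$. A {\em family of bubbles} is a family of holomorphic maps $g$ to $X$, defined on $\{|\omega|\geq1\}\cup\{\infty\}$ minus finitely many moving holes in $|\omega|>2$. It depends holomorphically on three parameters:
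\begin{itemize}
\item a holomorphic map $\beta:\{|\omega|\geq1\}\cup\{\infty\}\to\C^n$ with $\|\beta\|<\delta$;
\item a vector $\rho$ with $|\rho-\rho_0|<\delta$;
\item $P=(P_h)$ with $\|P\|<2$.
\end{itemize}
We require the following.
\begin{itemize}
\item[(B1)] On $1\leq|\omega|\leq2$ we have $y\circ g=\beta+\rho\omega+Q$, where $Q=Q(\beta,\rho,P)$ is holomorphic on $|\omega|\leq2$, $Q=O(\omega^2)$ and $|\rho\omega+Q|\leq1/4$. Moreover $|\rho+Q'|\geq\delta$ on $|\omega|\leq3/2$, and $g$ is an immersion on $|\omega|\geq3/2$.
\item[(B2)] Each hole has a capping system. Its collar has positive part $P_h$, its $\varphi_-$ satisfies the tameness bound, and $\|(\zeta_h,\eta_h)\|$ is within the tolerance.
\end{itemize}
If $\beta$ is constant, $g$ extends over $|\omega|\leq1$. A smooth point of $X$ is {\em good} if it lies in $\{|y|<\delta/4\}$ for some $y,\delta$ with the following property.
\begin{itemize}
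\item[(B3)] For each complex 2-plane $\Pi\subset\C^n$ there is a family of bubbles with $\rho\notin\Pi$ throughout, such that every virtual curve $g$ in it with constant $\beta$ satisfies $\dim\{s\in S(g):s(0)\in\Pi\}\leq2$.
\end{itemize}

\begin{lem}
There is $t_0>0$ such that for $F\in{\cal F}$ and $0<|t|<t_0$ every point of $X$ is smooth and good.
\end{lem}
{\bf Proof:} It suffices to take a degenerating sequence with points $z^0\in X$, and to show that $z^0$ is eventually smooth and good along a subsequence.

{\em Rescaling.} Normalize $\max|z^0_l|=1$, and let $C$ exceed all $|F|$ on the unit polydisc. Choose $r>0$ so that the numbers $c_l=\max(|z_l^0|,r)$ have product $C|t|$. The smallest of them is $c_q=r$, and $r^{N-1}\leq C|t|$. In the coordinates $\hat z_l=z_l/c_l$ the hypersurface is
\[G=\prod\hat z_l-\lambda F(c\hat z)=0,\qquad|\lambda|=1/C.\]
Pass to a subsequence along which $q$ is fixed and $\lambda$, $c$, $\hat z^0$ and $(\log c)/L$ converge. In the limit $c_q=0$ and $c\hat z^0\neq0$. Let $X^0$ be the part of the limit hypersurface where $c\hat z\neq0$.

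We have $\hat z_l\partial_lG=\prod\hat z_j-\lambda(z_l\partial_lF)(c\hat z)$. At a singular point of $X^0$ the case $l=q$ gives $\prod\hat z_j=0$, and the other cases then contradict nondegeneracy. So $X^0$ is smooth, and near any compact subset of it the hypersurfaces form a smooth family over the parameters $(\lambda,c,F)$. Choose linear coordinates $y$ centered at the limit of $\hat z^0$ which give a chart onto the unit ball on all nearby members.

The equation of $X^0$ is linear in $\hat z_q$, so $X^0$ contains the torus $\{\hat z_l\neq0,\ l\neq q\}$. The torus is dense, since $F(e_a)\neq0$ for all $a$. The nowhere vanishing residue form of $X^0$ restricts to its invariant volume form.

Let $u=\lim(\log c)/L$. Then $\max u_l=0$, $\sum u_l=-1$ and $u_q<0$. For $p\neq q$ take $s_p$ slightly larger than $-u_p$. The $q$-chart covers the segment from $u$ to $\xi^p=u+s_pe_p\in E_q$, and $\xi^p\in B_p$. Fix one $m$ for which Lemma 4 applies to all the $\xi^p$.

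{\em Curves in $X^0$.} Take an arc $\gamma$ in $X^0$ through $y=0$ whose other points lie in the torus. For $l\neq q$ write $\gamma_l(\omega^m)=(\omega^{k_l}/U_l(\omega))^m$ with $U_l(0)\neq0$, and put $k_0=m\sum k_l$. Choose general polynomials $A_l$ of degree $d+k_l$ which agree with $U_l$ modulo $\omega^{k_0+1}$, with $d$ large. Their roots are simple and distinct. The formulas
\[\hat z_l=(\omega^{k_l}/A_l)^m\qquad(l\neq q)\]
define a map $g_0$ from $\C P^1$ minus these roots to $X^0$, and $g_0(0)=\gamma(0)$. Let $k$ be the number of roots. Rescale $\omega$ so that $|y\circ g_0|<1/8$ on $|\omega|\leq3$.

Extend $g_0^*TX^0$ over the roots by the invariant frame of the torus. This bundle has degree $0$. Allow a simple pole in the direction $e_p$ at each root of $A_p$. We get a bundle ${\cal E}$ of degree $k$, whose sections are the infinitesimal deformations of $g_0$ with moving roots. It has the sections $\omega^je_p/A_p$ for $k_0\leq j\leq d$. So it is generically generated by line subsheaves of degree $d-k_0$, and we may assume that all its summands have degree at least $3$.

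Hence the deformations of $g_0$ fixing $g_0(0)$ are unobstructed, and the derivative at any point is a submersive function of the deformation. By transversality the general deformation is an immersion. We choose $n$ such immersions $g$, close to $g_0$, whose derivatives $\rho_0=g'(0)$ are linearly independent. Their bundles ${\cal E}$ still have summands of degree at least $3$.

{\em The families.} Fix one of these $g$, and remove small discs with coordinate $\tau$ around the roots. Consider maps to $X$ from the rest of $\{|\omega|\geq1\}$, close to $g$, together with small numbers $a_h$. Prescribe $\beta$ and $\rho$. At a root of $A_p$ impose (\ref{hole}) with
\[v=me_p,\qquad \tilde w=r_p/(\tau-a_h),\qquad r_p=e^{-s_pL/m}.\]
On the boundary of the fixed disc $P_h(\tilde w)=o(1)$. The linearization of the limit system has finite dimensional kernel, and its cokernel is $H^1({\cal E}(-2\cdot0))=0$. So there are solutions, holomorphic in $(\beta,\rho,P)$ on a fixed domain.

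By (\ref{hole}) they extend inside the $q$-chart up to $|\tilde w|=2$. The collars have $\xi=\xi^p+o(1)$ and $\varphi_-=O(r_p)$. So for small $\delta$, (B1) and (B2) eventually hold with any fixed choice of capping systems from Lemma 4.

{\em Property (B3).} Given $\Pi$, choose $g$ with $g'(0)\notin\Pi$. The bundle ${\cal N}={\cal E}/T\C P^1$ has rank $n-1$ and degree $k-2$, and its fiber at a root is $E_q/\C v$. Its sections whose value at $0$ lies in the image of $\Pi$ form a space of dimension $k$. A bundle on $\C P^1$ with a nonzero section has a section not vanishing at a given point. So we can go through the $k$ roots, and choose at each one a covector $\ell_h$ from Lemma 4 which lowers this dimension by one. Then a section $s$ of ${\cal E}$ with $s(0)\in\Pi$ which is annihilated by all $\ell_h$ is a vector field vanishing at $0$. These form a space of dimension $2$.

Use the capping systems of these $\ell_h$. Let $\tilde g$ be a virtual curve in the family, and let $s\in S(\tilde g)$. Near a hole $s=\dot a\,\partial_\tau x+s^0(\tau)+\dot P(\tilde w)$, where $s^0$ is holomorphic over the hole and $s^0+\dot P\in T_h$. Thus $\|\dot P\|=O(\|s^0\|)$, and (\ref{conormal}) gives
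\[|\ell_h(s^0(a_h))|\leq(\theta+O(Lr_p))\|s^0\|.\]
Let $\theta,\delta\to0$, go far along the sequence, and let the plane tend to $\Pi$. Normalized solutions then subconverge to elements of the 2-dimensional space above. So (B3) holds for small $\theta,\delta$, eventually, for all planes near $\Pi$. We conclude by compactness of the Grassmannian. Q.E.D.

\subsection{Grafting}
From now on $X$ is fixed as in Lemma 7. Let $f$ and $K$ be as in Theorem 2. In this section we approximate $f$ on $K$ by an immersed virtual curve.

Since $X$ is simply connected, $f$ extends from a smaller neighbourhood of $K$ to a continuous map on $\C P^1$. Take a fine triangulation. Apply Mergelyan's theorem to the union of the edges and of the triangles meeting $K$. We may then assume that $f$ is holomorphic near $A=\C P^1-\mathrm{int}\,D$, where $D$ is a nonempty finite union of disjoint closed discs missing $K$. We may also assume that each boundary circle maps into the set $\{|y|<\delta/4\}$ of a good point, and by general position that $f$ is an immersion on $A$.

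Enlarge $D$ slightly to $D'$ and put $C=D'\cap A$. Let $w$ be an affine coordinate with $\infty\notin D'$. Fix a family of bubbles for each disc. The formulas below are read on each disc separately. Write $T\mu(w)=\int\mu(z)(w-z)^{-1}$ for the Cauchy transform with respect to area.

Extend $y\circ f$ from a neighbourhood of $C$ to a smooth map $\tilde y$ on $D'$ with $|\tilde y|<\delta/4$. Then $\tilde y=h+T\mu$, where $h$ is holomorphic and $\mu$ has compact support in $\mathrm{int}\,D$.

Glue $f^*TX$ on $A$ to the trivial bundle on $D'$. By Runge's theorem its first cohomology is spanned by finitely many cocycles $T\chi_j|_C$, with $\chi_j$ smooth and supported in $\mathrm{int}\,D$. Let $f_1:A\to X$ and $\gamma:D'\to\C^n$ be holomorphic. Then
\[(f_1,\gamma,\lambda)\mapsto \Big(y\circ f_1-y\circ f-\gamma-\sum\lambda_jT\chi_j\Big)\Big|_C\]
is a Fredholm submersion at $(f,0,0)$. Let ${\cal R}$ be a holomorphic local right inverse with ${\cal R}(0)=(f,0,0)$. Put $\mu_\lambda=\mu+\sum\lambda_j\chi_j$, for small $\lambda$.

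Take a square grid of mesh $d$. Let $w_\nu$ be the centers of the squares meeting a fixed smoothly bounded compact subset of $\mathrm{int}\,D$ which contains all the supports. Fix $M$ with $|\mu_\lambda|<M\delta/2$. With signs alternating as on a chessboard, put
\[\varepsilon_\nu=\pm Md^2,\qquad\rho_\nu=\rho_0\pm\mu_\lambda(w_\nu)/M,\qquad\omega_\nu=\varepsilon_\nu/(w-w_\nu).\]
We look for a map which equals $f_1$ on $A$, is a bubble on each disc $|\omega_\nu|\geq1$, and is given by
\begin{equation}\label{graft}
y=h+\gamma+\sum_\nu\big(\rho_\nu\omega_\nu+Q_\nu(\omega_\nu)\big)
\end{equation}
where all $|\omega_\nu|\leq2$. Here the $Q_\nu=O(\omega^2)$ are unknown functions of norm less than $1$. Let $\beta_\nu$ be the right side of (\ref{graft}) without its $\nu$-th term.

We have $\varepsilon_\nu\rho_\nu=d^2(\mu_\lambda(w_\nu)\pm M\rho_0)$. Fix $w$ and omit the nearest center. The centers within distance $r$ of $w$ contribute $O(r)$ to $\sum\rho_\nu\omega_\nu$. The others give a Riemann sum, in which the alternating part tends to $0$. Also $\sum|\omega_\nu|^2=O(d^2\log(1/d))$. So with the nearest term omitted, (\ref{graft}) tends to $\tilde y+\gamma+\sum\lambda_jT\chi_j$ as $d\to0$, uniformly in $w$, $Q$ and $\lambda$. Let $e(Q,\lambda)$ be the difference between (\ref{graft}) and this limit on $C$.

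The pieces fit together if
\begin{equation}\label{system}
(f_1,\gamma,\lambda)={\cal R}(e(Q,\lambda)),\qquad Q_\nu=Q(\beta_\nu,\rho_\nu,P_\nu).
\end{equation}
As $d\to0$, the function $e$ and its derivatives tend to $0$, and so do the derivatives of $\beta_\nu$ with respect to $Q$. Substituting the first equation into the second, we get a contraction for small $d$. The solution has $\|\beta_\nu\|<\delta/2$ and depends holomorphically on $P=(P_\nu)$, $\|P\|<2$. Moreover $f_1\to f$ as $d\to0$.

By (B2) and the Cauchy estimates, the map $\Psi:P\mapsto(\zeta_h,\eta_h)_h$ satisfies the hypotheses of Lemma 5. We get a virtual curve close to $f$ on $A$. Fix a small $d$, and from now on call this virtual curve $f$. By (B1) it has no critical points where some $|\omega_\nu|\geq\delta$, and it has none on $A$. So it has finitely many critical points. They lie in $\mathrm{int}\,D$, outside the bubbles, and $|y|<\delta$ at each of them.

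{\em Adding a small bubble.} Let $w_0\in\mathrm{int}\,D$ be any point outside the bubbles with $|y(f(w_0))|<\delta$. Choose a family of bubbles and a vector $\rho$ in its range. Add the term $\rho\omega+Q(\omega)$ to (\ref{graft}), where $\omega=\varepsilon/(w-w_0)$ and $\varepsilon\to0$. This changes the old equations (\ref{system}), and hence the old components of $\Psi$, by $O(\varepsilon)$. The stability in Lemma 5 gives virtual curves $f_\varepsilon$. They converge to $f$ away from $w_0$, together with their old caps. Near $w_0$,
\begin{equation}\label{small}
y\circ f_\varepsilon=y\circ f+O(\varepsilon)+\rho\omega+Q(\omega),
\end{equation}
where the term $O(\varepsilon)$ is holomorphic on a fixed disc. Along a subsequence the bubble converges to a virtual curve $g$ of its family, with constant $\beta=y(f(w_0))$. This operation can be done at several points at once, and it can be repeated.

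Suppose that $\rho$ is not tangent to the branch of $f$ at $w_0$. The derivative of (\ref{small}) is
\[(y\circ f)'+O(\varepsilon)-\varepsilon(\rho+Q'(\omega))/(w-w_0)^2.\]
When $|\omega|$ and $|w-w_0|$ are below a small constant, the last term makes a definite angle with the complex line of the first, and it dominates the term $O(\varepsilon)$. For larger $|\omega|$ we use (B1). So $f_\varepsilon$ is an immersion on a fixed neighbourhood of $w_0$, minus the holes. We add such a bubble at each critical point, and obtain an immersed virtual curve.

\subsection{Removing the obstructions}
By Lemma 6(b), Theorem 2 follows from finitely many applications of the next lemma.

\begin{lem}
Let $f$ be an immersed virtual curve constructed as above, with $\dim S(f)>n$. One can add an arbitrarily small bubble so that $f_\varepsilon$ is immersed and $\dim S(f_\varepsilon)<\dim S(f)$.
\end{lem}
{\bf Proof:} By Lemma 6(a) the elements of $S(f)$ tangent to $f$ form a space of dimension $3\leq n$. So some $s_0\in S(f)$ is not tangent. Choose a generic $w_0\in\mathrm{int}\,D$ near $\partial D$, and translate so that $w_0=0$. Then $f'(0)$ and $s_0(0)$ span a plane $\Pi$, and we have the covector $\lambda$ of Lemma 6(c). Add a bubble from the family given by (B3), with $\lambda(\rho)\neq0$. The curve $f_\varepsilon$ is immersed, since $\rho\notin\Pi$.

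On the neck $\varepsilon/2\leq|w|\leq r$, with $r$ small and fixed, we write sections as Laurent series with values in $\C^n$. Let $Y_\varepsilon$ be the part of (\ref{small}) which is holomorphic in $w$. Then
\begin{equation}\label{fields}
wf_\varepsilon'=wY_\varepsilon'-\omega(\rho+Q'),\qquad f_\varepsilon'=Y_\varepsilon'-\varepsilon^{-1}\omega^2(\rho+Q').
\end{equation}
So for $s\in S(f_\varepsilon)$ there are unique numbers $a,b$ such that $\lambda$ annihilates the coefficients of $\omega$ and $\omega^2$ in
\[s^\flat=s-(aw+b)f_\varepsilon'.\]
By Lemma 6(a), $s^\flat$ satisfies the boundary conditions on the new bubble. Define a norm on $S(f_\varepsilon)$ by
\[\sup_{|w|\geq r/2}|s|+\sup_{|\omega|\geq1}|s^\flat|+|\varepsilon a|+|b|.\]

Take elements of norm $1$ as $\varepsilon\to0$, and a subsequence with $\varepsilon a\to a_0$ and $b\to b_0$. By (\ref{fields}), the part of $s$ with negative powers of $w$ tends to $-a_0\rho/w$. So $s$ subconverges to a section over $f$ which satisfies the boundary conditions and has a simple pole with residue $-a_0\rho$. Lemma 6(c) gives $a_0=0$, so the limit $s$ lies in $S(f)$.

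By (\ref{fields}) again, the part of $s^\flat$ with nonnegative powers of $w$ tends, for fixed $\omega$, to the constant $s(0)-b_0f'(0)$. So $s^\flat$ subconverges to an element $s^\flat\in S(g)$ with
\[s^\flat(0)=s(0)-b_0f'(0).\]
All four terms of the norm converge. So if $\dim S(f_\varepsilon)\geq\dim S(f)$ along a sequence, the limit triples $(s,s^\flat,b_0)$ contain a vector space of dimension $\dim S(f)$.

Suppose that such a triple has $s\in\C s_0$. Then $s^\flat(0)\in\Pi$. By (B3), $s^\flat$ is a combination of $\omega g'$ and $\omega^2g'$, and our normalization makes it zero. Thus $s(0)=b_0f'(0)$, which forces $s=0$ and $b_0=0$. So the space of triples injects into $S(f)/\C s_0$, a contradiction. This proves the lemma, and with it Theorem 2. Q.E.D.

\subsection{Quintics and other consequences}
Taking ${\cal F}$ to be a closed ball of nondegenerate forms, we see that Theorem 2 applies to a nonempty Euclidean open set of hypersurfaces in each dimension $n\geq3$. It also applies to the Fermat type quintics $z_1\cdots z_5=t\sum z_l^5$ of \cite[Section 3.2]{Gold}, for all small $t\neq0$.

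\begin{cor}
Let $X$ be as in Theorem 2. For every $k$, the $k$-tuples of points lying on one irreducible rational curve are dense in $X^k$ in the Euclidean topology. If $n=3$, the curves here and in Theorem 2 can be taken to be immersed with normal bundle ${\cal O}(-1)\oplus{\cal O}(-1)$.
\end{cor}
{\bf Proof:} Apply Theorem 2 to a locally constant map near $k$ points. Let $n=3$. The bundle $f_j^*TX$ has degree $0$, and its summands have degree at least $-1$. It contains a line subbundle of degree $2$ plus the total ramification of $f_j$. So there is no ramification, and $f_j^*TX={\cal O}(2)\oplus{\cal O}(-1)^2$. Q.E.D.

\begin{cor}
Let $X\subset\C P^{n+1}$ be a very general hypersurface of degree $n+2$, $n\geq3$. For every $k$, the $k$-tuples lying on one irreducible rational curve are Zariski dense in $X^k$.
\end{cor}
{\bf Proof:} Any two forms whose coefficients are algebraically independent over $\mathbb{Q}$ differ by an automorphism of the field $\C$, and this preserves the statement. One such form lies in the open set where Corollary 1 holds. Q.E.D.

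{\bf Remark 1}: One cannot prescribe exact values in Theorem 2, even at one point, since $X$ is not uniruled. The hypothesis $n\geq3$ is already needed in Lemma 4. For $n=2$ the group $SL(V)$ is trivial, which reflects the holomorphic 2-form, and no route with equal initial and final speeds expands.

\end{document}
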